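# Every large integer is a sum of two smooth numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Erdős's conjecture that every large integer $N$ is a sum of two $N^{\varepsilon}$-smooth numbers. A dispersion argument with a very short complementary divisor reduces the problem to bounds for short character sums, and the recent quasi-Riemann theorem supplies those bounds. Using only Burgess's classical bounds, we obtain the exponent $1/(3\sqrt e)+\varepsilon$ for all $N$, and $1/(4\sqrt e)+\varepsilon$ for cube-free $N$. Both improve the previous record.

## 1. Introduction

A positive integer is *$y$-smooth* if all its prime factors are at most $y$. Erdős conjectured that for every $\beta>0$, every large $N$ is a sum of two $N^\beta$-smooth numbers (see [4]; this is Problem 334 in Bloom's list of Erdős problems). The best previous results are the following.

* Balog [1] proved the statement in 1989 for $\beta>4/(9\sqrt e)=0.2695\ldots$
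* Jain [7] proved it in November 2026 for $\beta>103/(256\sqrt e)=0.2440\ldots$ One of his summands is even $(\log N)^{O(1)}$-smooth, a feature we do not recover.

Both deduce the exponent $(1-\vartheta)/\sqrt e$ from a level of distribution $\vartheta$ that is uniform in the residue class. Jain indicates that his level may be improvable. However, even the level $5/8$, known for small residues [15], would give only $0.2274\ldots$ in this formula.

**Theorem 1.** *For every $\varepsilon>0$, every sufficiently large integer $N$ is a sum of two $N^\varepsilon$-smooth positive integers. If $N$ has no prime factor $\le\log N$, there are $\gg_\varepsilon N$ such representations.*

Theorem 1 uses one recent result as a black box.

**Theorem Q** (OpenAI [13, Theorem 1.1]). *No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.*

This is a 2026 preprint with an accompanying Lean formalization; see also [9]. Any fixed constant below $1$ would serve in place of $7/8$. The next two theorems are independent of Theorem Q.

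**Theorem 2.** *If $\beta>1/(3\sqrt e)=0.2021\ldots$, every large $N$ is a sum of two $N^\beta$-smooth positive integers. For cube-free $N$, it suffices that $\beta>1/(4\sqrt e)=0.1516\ldots$*

Character sums cannot be avoided here. If $p\equiv3\pmod4$ is prime and $p=a+b$, then $a$ or $b$ is a quadratic nonresidue. So any exponent below $1/(4\sqrt e)$ improves Burgess's bound for the least nonresidue of such primes. Our main result goes in the opposite direction.

Call a set $\mathcal N$ of positive integers *$\theta$-admissible* if there is $\delta>0$ such that, for each fixed squarefree $r$,
$$
\sum_{u\le U}\chi(u)\ll_r N^{-\delta}(U+N^\theta) \tag{1}
$$
for all $U\ge1$, all $N\in\mathcal N$ coprime to $r$, and all nonprincipal $\chi \bmod rN$.

**Theorem 3.** *Let $0<\theta<1/2$ and $\beta>\theta/\sqrt e$, and let $\mathcal N$ be $\theta$-admissible. Every large $N\in\mathcal N$ with no prime factor $\le\log N$ has $\gg N$ representations as a sum of two $N^\beta$-smooth positive integers.*

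### Method and credit

We count solutions of $km+cl=N$. Our argument resembles the arrangement of Linnik's dispersion method in Pascadi [14, §2], which builds on work of Bombieri–Friedlander–Iwaniec, Drappeau and Maynard. One takes $k$ only slightly larger than the modulus $c$ and applies Cauchy–Schwarz in $(c,m)$. One then replaces $c$ by the complementary divisor $j=(k'-k)/c$. Since $j$ is tiny, the congruence modulo $j$ can be separated cheaply, and one can then average freely over the remaining variables.

Our setting is more extreme: $k$ and $c$ stay bounded as $N\to\infty$, but range over many scales. Every scale produces the same short family of shifts $jN$. Two estimates then take the place of Kloosterman sums.

* Large Fourier frequencies are bounded in absolute value, as in the theory of close divisors [5] and in Holowinsky's sieve method [6].
* Small frequencies are treated by the method of Matomäki and Radziwiłł [10]. That method was adapted to progressions in [8] and to divisor-bounded functions in [11]. We prove the version we need.

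The use of invariance under small dilations follows Tao [16]. I also recall a related use of nearby divisors and Cauchy–Schwarz, for a fixed shift, in OpenAI's 2026 work on correlations at consecutive integers; no result from that work is used. The gain of $1/\sqrt e$ adapts Balog's device.

### Standard tools

We use Mertens' estimates, the Siegel–Walfisz theorem, the Pólya–Vinogradov inequality, the upper-bound sieve, and Buchstab's asymptotic for integers without small prime factors; see [12]. We also use two further results.

* **Burgess [3].** For nonprincipal $\chi\bmod q$, we have $\sum_{u\le U}\chi(u)\ll_{\ell,\varepsilon}U^{1-1/\ell}q^{(\ell+1)/(4\ell^2)+\varepsilon}$. This holds for $\ell\le3$, and for every $\ell$ if $q$ is cube-free.
* **Smooth numbers in a fixed progression [2].** Fix $\beta>0$, reals $0<a_1<a_2$, and a residue class modulo $q_0$. The class contains $(\rho(1/\beta)+o(1))(a_2-a_1)N/q_0$ integers in $[a_1N,a_2N]$ that are $N^\beta$-smooth. Here $\rho>0$ is Dickman's function. (For a non-reduced class, divide out the common factor.)

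## 2. Deduction of Theorems 1 and 2

Burgess's bound gives (1) whenever $\theta>(\ell+1)/(4\ell)$. Thus the set of all positive integers is $\theta$-admissible for $\theta>1/3$, and the set of cube-free integers is $\theta$-admissible for $\theta>1/4$.

Theorem Q gives admissibility for every $\theta>0$, by Littlewood's standard argument. For nonprincipal $\chi \bmod q$, the function $\log L(s,\chi)$ is analytic in $\operatorname{Re}s>7/8$. Its real part there is at most $\log(q(|\operatorname{Im}s|+2))+O(1)$. The Borel–Carathéodory and three-circles theorems give
$$L(s,\chi)\ll_\varepsilon (q(|\operatorname{Im}s|+2))^\varepsilon\qquad(\operatorname{Re}s\ge9/10).$$
Perron's formula then gives $\sum_{u\le U}\chi(u)\ll_\theta U^{19/20}q^{\theta/40}$. This implies (1) with $\delta=\theta/40$.

Theorem 3 therefore proves Theorems 1 and 2 when $N$ has no prime factor $\le\log N$. In general, as in [7], write $N=N_1N_2$, where $N_1$ is the largest $(\log N)$-smooth divisor of $N$.

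If $N_2=1$, use $N=N/p+(p-1)N/p$ for any prime $p\mid N$. Otherwise $N_2>\log N$ is large, has no prime factor $\le\log N_2$, and is cube-free if $N$ is. Multiply a representation of $N_2$ by $N_1$. ∎

The rest of the paper proves Theorem 3. We may assume $\beta<\theta$ and $\delta\le1/10$. From now on "smooth number" means $N^\beta$-smooth number, and $N\to\infty$ through the integers in Theorem 3. In particular, $N$ is eventually coprime to any fixed integer, and $\sum_{p\mid N}1/p\to0$. Put
$$z=\exp\sqrt{\log N}.$$

## 3. A divisor sum that detects smooth numbers

**Lemma 4.** *There are real $\lambda_d$, supported on integers $d\le N^{1-\theta}$ with no prime factor $\le z$, such that $G(n)=\sum_{d\mid n}\lambda_d$ has the following properties.*

*(a) $\sum_{d\mid n}|\lambda_d|\ll1$ for $1\le n\le N^2$. Hence $\sum_d|\lambda_d|/d\ll1$.*

*(b) $\mathfrak m:=\sum_d\lambda_d/d\gg1$.*

*(c) All but $o(N)$ of the $n\le N$ with $G(n)>0$ are smooth.*

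*Proof.* Write $\langle n\rangle=\log n/\log N$. Fix $\kappa>0$ with
$$\log\frac{\theta+4\kappa}{\beta}<\frac12,\qquad 2\theta+6\kappa<1.$$
Fix an integer $s>1/\beta$. Let $\mathcal W$ be the set of products of $s$ distinct primes $p$ satisfying
$$1-2\theta-6\kappa\le s\langle p\rangle\le1-2\theta-4\kappa.$$
Every $w\in\mathcal W$ is smooth, and $\sum_{w\in\mathcal W}1/w\asymp1$. Also
$$x_w:=\tfrac12(1-\langle w\rangle)\in[\theta+2\kappa,\theta+3\kappa].$$

Let $\mathcal R$ be the set of positive integers with no prime factor $\le N^\eta$. Here $\eta<\min(\kappa,\beta)$ is a positive constant, small enough that $\mathcal W\subset\mathcal R$. Define
$$\mathcal R_w=\{u\in\mathcal R:|\langle u\rangle-x_w|\le\kappa\},\qquad \Theta_w(u)=\max(0,\kappa-|\langle u\rangle-x_w|).$$
Let $f(u)=1$ if $u$ is smooth and $f(u)=-1$ otherwise. Set
$$\sigma(n)=\eta+\sum_{\substack{p\mid n\\z<p\le N^\eta}}\langle p\rangle,\qquad
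G(n)=\sum_{w\in\mathcal W}\ \sum_{\substack{u\in\mathcal R_w\\uw\mid n}}\big(\Theta_w(u)f(u)-\sigma(n)\big).$$
Expanding $\sigma$ writes $G$ as a divisor sum over $d=uw$ and $d=uwp$. These satisfy $\langle d\rangle\le1-x_w+\kappa+\eta\le1-\theta$.

An integer $n\le N^2$ has at most $2^{2/\eta}$ divisors in $\mathcal R$, and $\sigma(n)\le3$. This proves the first claim in (a). The second follows by averaging over $n\le N$.

For (b), Mertens' estimate gives
$$\mathfrak m=\sum_{w\in\mathcal W}\frac1w\sum_{u\in\mathcal R_w}\frac{\Theta_w(u)f(u)-2\eta+o(1)}u .$$
Consider the measure with mass $\eta/u$ at $\langle u\rangle$ for each $u\in\mathcal R$. As $N\to\infty$, it converges vaguely to $\omega(x/\eta)1_{x\ge\eta}\,dx$ plus a mass $\eta$ at $0$, where $\omega$ is Buchstab's function. As $\eta\to0$, this limit converges to $e^{-\gamma}dx$ on $[0,\infty)$.

Let $o^*(1)$ denote a quantity tending to zero in this iterated limit. The translates of a tent function are equicontinuous, so uniformly in $w$ and $p$,
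$$\eta\sum_{u\in\mathcal R}\frac{\Theta_w(u)}u=e^{-\gamma}\kappa^2+o^*(1),\qquad
\eta\sum_{u\in\mathcal R}\frac{\Theta_w(pu)}u\le e^{-\gamma}\kappa^2+o^*(1).$$
Also $\eta\sum_{u\in\mathcal R_w}1/u\ll1$. Since $f(u)\ge1-2\#\{p\mid u:p>N^\beta\}$, the inner sum in $\mathfrak m$ is at least
$$\frac1\eta\Big(e^{-\gamma}\kappa^2\Big(1-2\log\frac{\theta+4\kappa}\beta\Big)+o^*(1)\Big).$$
Fixing $\eta$ small enough proves (b).

For (c), let $n^*$ be the largest divisor of $n$ in $\mathcal R$. All but $o(N)$ integers $n\le N$ exceed $N^{1-\eta/2}$, have $z$-smooth part at most $N^{\eta/2}$, and have no repeated prime factor above $z$. For these $n$,
$$0\le1-\langle n^*\rangle\le\sigma(n).$$
Suppose such an $n$ is not smooth. Let $w\in\mathcal W$ divide $n$, and let $uv=n^*/w$. Then $f(u)+f(v)\le0$ and $|\langle u\rangle+\langle v\rangle-2x_w|\le\sigma(n)$. Hence
$$\Theta_w(u)f(u)+\Theta_w(v)f(v)\le|\Theta_w(u)-\Theta_w(v)|\le\sigma(n)\big(1_{u\in\mathcal R_w}+1_{v\in\mathcal R_w}\big).$$
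Summing over $(u,v)$ and $w$ gives $G(n)\le0$. ∎

Put $g=G-\mathfrak m$. Then $g(n)=\sum_{d\mid n}\lambda'_d$, where $\lambda'$ satisfies the support condition and property (a) of Lemma 4, and
$$\sum_d\lambda_d'/d=0. \tag{2}$$

## 4. The weighted count

### Parameters

Let $B$ be a large constant. **All estimates below are for $N\ge N_0(B)$.** Implied constants do not depend on $B$ unless this is indicated. The notations $B^{o(1)}$ and $o(\log B)$ refer to $B\to\infty$. Other $o$-terms refer to $N\to\infty$.

Put
$$T=B^{0.42},\qquad X=TN,\qquad \alpha=\delta/10,$$
$$P_1=B^{1/400},\quad \log P_{\nu+1}=(\log P_\nu)^2,\quad Q_\nu=P_\nu^{(\nu+1)^2},\quad H_\nu=P_\nu^{\alpha/(10\nu^2)}.$$
Write $H=H_1=B^{\alpha/4000}$, and note that $H\le B^{10^{-5}}$. Since $\log P_\nu=(\log P_1)^{2^{\nu-1}}$, for large $B$ and all $\nu\ge2$ we have
$$\max(B,Q_{\nu-1},\log Q_\nu)\le H_\nu^{1/10},\qquad \frac{4\log\log Q_\nu}{\log P_{\nu-1}}\le\frac\alpha{\nu^2}. \tag{3}$$

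Let $\mathcal Q_\nu$ be the set of primes in $(P_\nu,Q_\nu]$. These sets are disjoint. Let $J$ be the largest index with $\log P_J\le(\log N)^{1/3}$. Then $J\to\infty$, $\log P_J>(\log N)^{1/6}$ and $Q_J\le z$.

Let $\mathcal S_\nu$ be the set of positive integers that have no prime factor $\le P_1$ and have a prime factor in each of $\mathcal Q_1,\dots,\mathcal Q_\nu$. Put $\mathcal S=\mathcal S_J$.

We have $\prod_{p\in\mathcal Q_\nu}(1-1/p)\le2/(\nu+1)^2$. So the periodic set $\mathcal S_\nu$ has density $\gg1/\log B$, uniformly in $\nu$. By the upper-bound sieve,
$$\#\{n\le x:n\in\mathcal S_\nu\setminus\mathcal S\}\ll x/\nu\qquad(x\ge N,\ \nu\le J). \tag{4}$$

Let $\mathcal P$ be the set of primes in $(B,e^B]$ that lie in no $\mathcal Q_\nu$, and let $\Pi$ be their product. Only $O(\log\log B)$ indices $\nu$ have $P_\nu\le e^B$. Therefore
$$\sum_{p\le e^B,\ p\notin\mathcal P}\frac1p=o(\log B). \tag{5}$$
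Finally put $h=g1_{\mathcal S}$. This function is bounded on $[1,N^2]$, and
$$h(kn)=h(n)\qquad(k\mid\Pi). \tag{6}$$

### The count

Fix nonzero, nonnegative $C^\infty$ functions $V$ and $\psi$, supported in $[1/8,1/4]$ and $[1,2]$ respectively. For an arithmetic function $f$, define
$$R(f)=\sum_{c\le e^B}\ \sum_{m\text{ smooth}}V\Big(\frac{Tcm}N\Big)\sum_{\substack{k\mid\Pi,\ l\in\mathcal S\\km+cl=N}}\psi\Big(\frac k{Tc}\Big)f(l).$$
On the support of the weights, $km\le N/2$. Hence $km+cl=N$ forces $1\le l\le N$.

The main estimate is the following. It is proved in §7.

**Proposition 5.**
$$\Sigma:=\sum_{c,m\ge1}V\Big(\frac{Tcm}N\Big)\bigg(\sum_{\substack{k\mid\Pi,\ l\ge1\\km+cl=N}}\psi\Big(\frac k{Tc}\Big)h(l)\bigg)^2\ll XBH^{-1/12}.$$

**Lemma 6.** $R(1)\ge NB^{1-o(1)}$.

*Proof.* Fix coprime $k\mid\Pi$ and $c\le e^B$. The solutions of $km+cl=N$ have the form $(m_0+cu,\ l_0-ku)$ with $u\in\mathbb Z$. Also $k$ is coprime to the period of $\mathcal S_\nu$. Equidistribution of smooth numbers in fixed progressions therefore gives, for each fixed $\nu$ and large $N$,
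$$\sum_{\substack{km+cl=N\\m\text{ smooth},\ l\in\mathcal S_\nu}}V\Big(\frac{Tcm}N\Big)\gg\frac N{Tc^2\log B}.$$
The constant is independent of $\nu$. Taking $\nu$ large in terms of $B$ and using (4), we get the same bound with $\mathcal S$ in place of $\mathcal S_\nu$.

Let $k\mid\Pi$ with $1<k\le e^B$, so that $k>B$. There are $\gg k/T$ integers $c\le k/T$ with $\psi(k/(Tc))\gg1$. The number of these not coprime to $k$ is at most
$$\frac kT\sum_{p\mid k}\frac1p\le\frac k{T\log B}.$$
Thus
$$R(1)\gg\frac N{\log B}\sum_{k\mid\Pi,\ 1<k\le e^B}\frac1k.$$

Give weight $1/k$ to each $k\mid\Pi$ composed of primes $\le e^{B/4}$. The total weight is $B^{1-o(1)}$ by (5). The weighted mean of $\log k$ is at most $\sum_{p\le e^{B/4}}(\log p)/p\le B/2$. So at least half of the weight lies on $k\le e^B$. ∎

*Proof of Theorem 3 from Proposition 5.* By Cauchy–Schwarz,
$$R(g)^2\le\Sigma\sum_{c\le e^B}\sum_mV\Big(\frac{Tcm}N\Big)\ll\frac{NB}T\,\Sigma\ll N^2B^2H^{-1/12}.$$
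Since $H$ is a fixed positive power of $B$, we can fix $B$ so large that
$$R(G)=\mathfrak mR(1)+R(g)\ge N$$
for all large $N$.

Each summand of $R(G)$ is $O(1)$, and each $l$ occurs in $O_B(1)$ summands. By Lemma 4(c), there are $\gg_BN$ solutions of $km+cl=N$ with $k,c=O_B(1)$ and with both $m$ and $l$ smooth. Then $km$ and $cl$ are smooth. Each pair $(km,cl)$ arises $O_B(1)$ times. ∎

## 5. Mean values of divisor weights

For a Dirichlet character $\chi$ of modulus at most $T$ and real $t$, put
$$D_{\chi,t}(n)=\sum_{k\mid(n,\Pi)}\chi(k)k^{it}=\prod_{p\mid(n,\Pi)}\big(1+\chi(p)p^{it}\big)\qquad(n\in\mathbb Z).$$
For principal $\chi$ this does not depend on the modulus, and we call it $D_t$. Put
$$D=D_0,\qquad D^\flat=D\cdot1_{D\le B^{1.4}}.$$

Call a finite arithmetic progression $\mathcal A$ *long* if it has at least $\Pi$ terms and its difference is coprime to $\Pi$. Let $f_1,f_2$ be nonnegative multiplicative functions of $(n,\Pi)$, and let $(b,\Pi)=1$. No $p\in\mathcal P$ divides both $n$ and $n+b$. So for long $\mathcal A$, the Chinese remainder theorem gives
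$$\sum_{n\in\mathcal A}f_1(n)f_2(n+b)\le2|\mathcal A|\exp\sum_{p\in\mathcal P}\frac{f_1(p)+f_2(p)-2}p. \tag{7}$$
In particular,
$$\sum_{n\in\mathcal A}D^\flat(n)^2\le B^{1.4}\sum_{n\in\mathcal A}D(n)\ll|\mathcal A|B^{2.4},\qquad \sum_{n\in\mathcal A}D(n)D(n+b)\ll|\mathcal A|B^2. \tag{8}$$
We have $D-D^\flat\le B^{-0.014}D^{1.01}$ and $2^{1.01}-0.014<2-10^{-5}$. So (7) also gives
$$\sum_{n\in\mathcal A}(D-D^\flat)(n)\,D(n+b)\ll|\mathcal A|B^2/H. \tag{9}$$

Let $q=rN$ with $r\le P_1$, and let $B^{0.4}q\le Z\le4X$. If $0<|j|\le Z/q$, then $|j|<B$, so $(jq,\Pi)=1$. Hence (8) gives
$$\sum_{n\in\mathcal A}D^\flat(n)\sum_{|j|\le Z/q}D^\flat(n+jq)\ll|\mathcal A|B^2Z/q. \tag{10}$$

Next define
$$\mathcal M(\chi,t)=\exp\sum_{p\in\mathcal P}\frac{|1+\chi(p)p^{it}|-1}p.$$
Trivially $\mathcal M(\chi,t)\ll B$.

**Lemma 7.** *There is an absolute constant $A$ such that the following bounds hold uniformly for $\chi$ of modulus at most $T$ and $|t|\le B$.*

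*(i) If $\chi$ is principal and $1/B\le|t|\le1$, then $\mathcal M(\chi,t)\le B^{1+o(1)}(B|t|)^{\sqrt2-2}$.*

*(ii) If $\chi$ is nonprincipal or $|t|\ge1$, then $\mathcal M(\chi,t)\le B^{\sqrt2-1+o(1)}$.*

*(iii) If $\chi$ has order greater than $A$, then $\mathcal M(\chi,t)\le B^{0.28+o(1)}$.*

*Proof.* For $|w|=1$, concavity of the square root gives
$$|1+w|=\sqrt{2+2\operatorname{Re}w}\le\sqrt2+\operatorname{Re}w/\sqrt2. \tag{11}$$

For (i), use $|1+w|\le2$ when $p\le e^{1/|t|}$, and (11) for larger $p$. The prime number theorem gives $\sum_{e^{1/|t|}<p\le e^B}p^{it-1}\ll1$. With (5), this yields
$$\log\mathcal M\le\log(1/|t|)+(\sqrt2-1)\log(B|t|)+o(\log B),$$
which is (i).

Now suppose that $|t|\le B^2$, and that $\chi$ is nonprincipal or $|t|\ge1$. For any fixed $\varepsilon>0$, Siegel–Walfisz and partial summation give
$$\sum_{\exp(B^\varepsilon)<p\le e^B}\chi(p)p^{it-1}=1_{\chi\text{ principal}}\int_{B^\varepsilon}^Be^{itu}\frac{du}u+O_\varepsilon(1)\ll_\varepsilon1.$$
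The smaller primes contribute at most $\varepsilon\log B+O(1)$. Hence, uniformly,
$$\sum_{p\in\mathcal P}\chi(p)p^{it-1}=o(\log B). \tag{12}$$
Together with (11), this proves (ii).

The mean of $|1+w|$ on the unit circle is $4/\pi<1.28$. So $|1+w|$ has a trigonometric polynomial majorant, of some degree $A$, with constant term at most $1.28$. Applying (12) to $(\chi^a,at)$ for $0<|a|\le A$ proves (iii). ∎

## 6. A mean square over characters modulo $rN$

For real $t$, put
$$F(n)=h(n)D_t(n)1_{D(n)\le B^{1.4}},\qquad \widehat F(\chi,t_1)=\frac1X\sum_{n\le2X}F(n)\chi(n)n^{it_1}.$$

**Proposition 8.** *Let $q=rN$ with $r\le P_1$ squarefree. Uniformly in real $t$ and $t_1$,*
$$\sum_{\chi\bmod q}|\widehat F(\chi,t_1)|^2\ll(1+t_1^2)B^2/H.$$

*Proof.* We suppress $t_1$ from the notation. By orthogonality,
$$\sum_{\chi\bmod q}\Big|\sum_{n\le Z}b_n\chi(n)\Big|^2\le q\sum_{\substack{n,n'\le Z\\n\equiv n'\ (q)}}|b_nb_{n'}|\le(Z+q)\sum_{n\le Z}|b_n|^2. \tag{13}$$

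**Step 1: factorization.** Fix $\nu\le J$. Split $\mathcal Q_\nu$ into $O(H_\nu\log Q_\nu)$ nonempty blocks
$$I=\mathcal Q_\nu\cap(Y,Y(1+1/H_\nu)],\qquad P_\nu\le Y=Y_I\le Q_\nu.$$
Let $\omega_\nu(n)$ count the primes of $\mathcal Q_\nu$ dividing $n$. Define $F_\nu$ like $F$, but without requiring a prime factor in $\mathcal Q_\nu$. Then $F(pm)=F_\nu(m)$ for $p\in\mathcal Q_\nu$, and $F_\nu\ll D^\flat$. Put
$$S_I(\chi)=\frac1Y\sum_{p\in I}\chi(p)p^{it_1},\qquad M_I(\chi)=\frac YX\sum_{m\le2X/Y}\frac{F_\nu(m)\chi(m)m^{it_1}}{1+\omega_\nu(m)}.$$

If $n$ is divisible by no $p^2$ with $p\in\mathcal Q_\nu$, then
$$F(n)=\sum_{\substack{pm=n\\p\in\mathcal Q_\nu}}\frac{F_\nu(m)}{1+\omega_\nu(m)}.$$
Consequently
$$\widehat F=\sum_IS_IM_I+E_\nu,\qquad E_\nu(\chi)=\frac1X\sum_nb_n\chi(n). \tag{14}$$
Here $b_n\ll D^\flat(n)$. The $b_n$ are supported on the interval $(2X,2X+2X/H_\nu]$ and on the multiples of $p^2$ up to $2X$, for $p\in\mathcal Q_\nu$. These progressions have total size $O(X/H_\nu)$, and for $\nu=1$ they are all long. By (13), together with (10) when $\nu=1$,
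$$\sum_\chi|E_1|^2\ll B^2/H,\qquad\sum_\chi|E_\nu|^2\ll B^{2.8}/H_\nu. \tag{15}$$

Put $\alpha_\nu=\alpha(2-1/\nu)$. Let $\mathcal X_\nu$ consist of the characters for which $\nu\le J$ is the least index such that
$$|S_I(\chi)|\le Y_I^{-\alpha_\nu}\quad\text{for every block }I\subset\mathcal Q_\nu.$$
Let $\mathcal U$ be the set of characters with no such index.

**Step 2: the set $\mathcal X_1$.** For $I\subset\mathcal Q_1$ we have $Y\le Q_1=B^{0.01}$, so $2X/Y\ge B^{0.4}q$. Hence (13) and (10) give $\sum_\chi|M_I|^2\ll B^2$. By (14), (15) and Cauchy–Schwarz,
$$\sum_{\chi\in\mathcal X_1}|\widehat F|^2\ll(H\log Q_1)^2P_1^{-2\alpha}B^2+B^2/H\ll B^2/H.$$

**Step 3: the sets $\mathcal X_\nu$ with $\nu\ge2$.** Each $\chi\in\mathcal X_\nu$ has a block $I'\subset\mathcal Q_{\nu-1}$ with $|S_{I'}(\chi)|>Y'^{-\alpha_{\nu-1}}$, where $Y'=Y_{I'}$. There are at most $Q_{\nu-1}$ choices of $I'$. Fix $I'$ and a block $I\subset\mathcal Q_\nu$, and put $\ell=\lceil\log Y/\log Y'\rceil$. Then
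$$S_{I'}^\ell M_I=\frac Y{XY'^\ell}\sum_{n\le Z}a_n\chi(n),\qquad Z=2^{\ell+1}XY'^\ell/Y\ge q.$$
Here $a_n\ll B^{1.4}\,\ell!\,\tau_{I'}(n)$, where $\tau_{I'}(n)$ counts the divisors of $n$ composed of primes in $I'$. Since $\tau^2\le\tau_4$,
$$\sum_{n\le Z}\tau_{I'}(n)^2\le Z\prod_{p\in I'}(1-1/p)^{-3}\ll Z.$$

We have $2\ell\le4\log Y/\log P_{\nu-1}\le\log Q_\nu$. So (13) and (3) give
$$\sum_\chi|S_{I'}^\ell M_I|^2\ll B^{2.8}(2\ell)^{2\ell}\le B^{2.8}Y^{\alpha/\nu^2}.$$
Also $Y'^\ell\le YQ_{\nu-1}$ and $\alpha_\nu-\alpha_{\nu-1}\ge\alpha/\nu^2$. The sum of $|S_IM_I|^2$ over the characters of $\mathcal X_\nu$ attached to $I'$ is therefore at most
$$Y^{-2\alpha_\nu}Y'^{2\ell\alpha_{\nu-1}}\sum_\chi|S_{I'}^\ell M_I|^2\ll B^{2.8}Q_{\nu-1}Y^{-\alpha/\nu^2}\le B^{2.8}Q_{\nu-1}H_\nu^{-10}.$$
Summing over $I$ and $I'$, and using (14), (15) and (3), we get
$$\sum_{\chi\in\mathcal X_\nu}|\widehat F|^2\ll(H_\nu\log Q_\nu)^2B^{2.8}Q_{\nu-1}^2H_\nu^{-10}+B^{2.8}/H_\nu\ll H_\nu^{-1/2}.$$
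The sum of these bounds over $\nu\ge2$ is $O(1)$.

**Step 4: the size of $\mathcal U$.** Each $\chi\in\mathcal U$ has $|S_I(\chi)|>Y^{-2\alpha}$ for one of the at most $z$ blocks $I\subset\mathcal Q_J$. Take $\ell=\lceil\log q/\log Y\rceil\ll(\log N)^{5/6}$. By (13),
$$\sum_\chi|S_I|^{2\ell}\ll4^\ell\,\ell!^2=N^{o(1)}.$$
Thus $|\mathcal U|\le z(qz)^{4\alpha}N^{o(1)}\le N^{\delta/2}$.

By Pólya–Vinogradov, for each $\chi\in\mathcal U$,
$$\sum_{\chi'\in\mathcal U}\Big|\sum_{n\le2X}\chi(n)\overline{\chi'(n)}\Big|\ll X+|\mathcal U|\sqrt q\log q\ll X.$$
The norm of a Gram matrix is at most its largest absolute row sum. So for arbitrary $b_n$,
$$\sum_{\chi\in\mathcal U}\Big|\sum_{n\le2X}b_n\chi(n)\Big|^2\ll X\sum_{n\le2X}|b_n|^2. \tag{16}$$

**Step 5: the contribution of $\mathcal U$.** Define $F^*$ like $F$, with $\mathcal S$ replaced by $\mathcal S_{\lceil B^3\rceil}$. By (4) and (16),
$$\sum_{\chi\in\mathcal U}|\widehat F-\widehat{F^*}|^2\ll B^{2.8}/B^3\ll1.$$

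Now $F^*(n)$ is $g(n)$ times a function of $(n,M)$ bounded by $B^{1.4}$, where $M$ depends only on $B$. By Möbius inversion,
$$F^*(n)=g(n)\sum_{b\mid(n,M)}a(b),\qquad a(b)\ll_B1.$$
Every $d$ in the support of $\lambda'$ is coprime to $M$. Hence
$$X\widehat{F^*}(\chi)=\sum_{b\mid M}\sum_da(b)\lambda'_d\,\chi(bd)(bd)^{it_1}\sum_{u\le2X/(bd)}\chi(u)u^{it_1}. \tag{17}$$

The inner sum has length $\gg_BN^\theta$. For nonprincipal $\chi$, (1) and partial summation give
$$\widehat{F^*}(\chi)\ll_B(1+|t_1|)N^{-\delta}\log N.$$
Since $|\mathcal U|\le N^{\delta/2}$, these characters contribute $(1+t_1^2)\,o(1)$.

It remains to treat the principal character. The function $F^*$ is supported on integers coprime to $r$, and only $o(X)$ integers up to $2X$ share a factor with $N$. So we may replace $\chi$ by the constant $1$ in (17), with error $o(X)$. We then use
$$\sum_{u\le U}u^{it_1}=\frac{U^{1+it_1}}{1+it_1}+O\big((1+|t_1|)\log2U\big).$$
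The main terms cancel by (2). The errors total $O_B((1+|t_1|)N^{1-\theta}\log N)$. So the principal character also contributes $(1+t_1^2)\,o(1)$. ∎

## 7. Proof of Proposition 5

Expand the square in $\Sigma$. Whenever a term is present, $c\le\Pi$. So $(c,N)=1$, and hence $(c,m)=1$. Two solutions $(k,l)$ and $(k',l')$ for the same $(c,m)$ therefore satisfy
$$k'-k=jc,\qquad l-l'=jm$$
for some integer $j$. The support of $\psi$ gives $|j|\le T$.

### The diagonal

For given $k$ and $c$, the variable $m$ lies in at most one class modulo $c$. The terms with $j=0$ therefore contribute
$$\ll\sum_{k\mid\Pi}\ \sum_{k/(2T)\le c\le k/T}\frac N{Tc^2}\ll N\sum_{k\mid\Pi}\frac1k\ll NB=XB/T.$$
This is acceptable.

### Switching to the complementary divisor

For $j\ne0$ put $n=k'l$ and $n'=kl'$. Then
$$n-n'=jN,\qquad k'\mid(n,\Pi),\qquad k\mid(n',\Pi),\qquad k\equiv k'\pmod j. \tag{18}$$
By (6), $h(l)h(l')=h(n)h(n')$.

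Conversely, suppose (18) holds with $0<|j|\le T$. Put $l=n/k'$ and $l'=n'/k$. Since $(k,j)=1$, we have $l\equiv l'\pmod j$. The integers $c=(k'-k)/j$ and $m=(l-l')/j$ then satisfy $km+cl=k'm+cl'=N$.

We now express the weights in the new variables. For real $x,x'$ and $w>0$, put
$$s=x-x',\qquad \xi=\frac s{e^{sw}-1},\qquad \xi'=\xi+s=\xi e^{sw},\qquad v=\frac{\xi-x'}{\xi\xi'},$$
with $\xi=1/w$ when $s=0$. Define
$$\Phi(x,x',w)=V(v)\psi(\xi)\psi(\xi').$$
We have $x=\xi'(1-v\xi)$ and $x'=\xi(1-v\xi')$. Also $w$ is the mean of $1/u$ for $u$ between $\xi$ and $\xi'$. Thus $\Phi$ is supported where
$$x,x'\in[1/2,2],\qquad|x-x'|\le1,\qquad w\in[1/2,1].$$
It extends by zero to a function in $C_c^\infty(\mathbb R^3)$, which is independent of $B$ and $N$.

Now take
$$x=\frac nX,\qquad x'=\frac{n'}X,\qquad w=\frac Tj\log\frac{k'}k.$$
Then $w>0$ exactly when $c>0$. In that case
$$s=\frac jT,\qquad\xi=\frac k{Tc},\qquad\xi'=\frac{k'}{Tc},\qquad v=\frac{Tcm}N.$$
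So $\Phi$ equals the original weight, and its support enforces $c,m>0$.

Write $\Phi(x,x',w)=\int\widetilde\Phi(x,x',u)e^{iuw}\,du$, where $\widetilde\Phi\ll(1+|u|)^{-10}$. Substitute $u=jt/T$, so that $e^{iuw}=(k'/k)^{it}$. Detect $k\equiv k'\pmod j$ with characters. The off-diagonal part of $\Sigma$ is then exactly
$$\sum_{0<|j|\le T}\frac{|j|}{T\varphi(|j|)}\sum_{\chi\bmod|j|}\int_{\mathbb R}\sum_{n-n'=jN}h(n)h(n')D_{\chi,t}(n)\overline{D_{\chi,t}(n')}\,\widetilde\Phi\Big(\frac nX,\frac{n'}X,\frac{jt}T\Big)dt. \tag{19}$$
Call $(\chi,t)$ *major* if $\chi$ is principal and $|t|\le H^{1/2}/B$, and *minor* otherwise.

### Minor pairs

By (7), the sum over $n,n'$ in (19) is
$$\ll X\mathcal M(\chi,t)^2(1+|jt|/T)^{-10}.$$
We also use
$$\sum_{j\le T}\frac j{\varphi(j)}\ll T,\qquad\sum_{j\le T}\frac1{\varphi(j)}\ll\log B,\qquad\frac{|j|}T\int_{\mathbb R}\Big(1+\frac{|jt|}T\Big)^{-10}dt\ll1.$$
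There are four cases.

1. The range $|t|>B$ contributes $\ll XTB^2(B/T)^{-9}\ll X$.

2. By Lemma 7(i), principal characters with $H^{1/2}/B<|t|\le1$ contribute
$$\ll XB^{2+o(1)}\int_{H^{1/2}/B}^1(Bt)^{2\sqrt2-4}\,dt\ll XB^{1+o(1)}H^{-(3-2\sqrt2)/2}.$$
This is $O(XBH^{-1/12})$, because $(3-2\sqrt2)/2>1/12$.

3. Modulo $|j|$ there are at most $A^{2+\#\{p\,:\,p\mid j\}}=B^{o(1)}$ characters of order at most $A$. By Lemma 7(ii), their remaining minor pairs contribute $\ll XB^{2\sqrt2-2+o(1)}\ll XB^{0.9}$.

4. By Lemma 7(iii), characters of order greater than $A$ with $|t|\le B$ contribute $\ll XTB^{0.56+o(1)}=XB^{0.98+o(1)}$.

The minor pairs therefore contribute $O(XBH^{-1/12})$.

### Major pairs

Put $\Phi_t(x,x')=\widetilde\Phi(x,x',(x-x')t)$. The major pairs contribute $\int_{|t|\le H^{1/2}/B}\mathcal C(t)\,dt$, where
$$\mathcal C(t)=\frac1T\sum_{0<|j|\le T}\frac{|j|}{\varphi(|j|)}\sum_{n-n'=jN}h(n)D_t(n)\overline{h(n')D_t(n')}\,\Phi_t\Big(\frac nX,\frac{n'}X\Big).$$
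It suffices to prove $\mathcal C(t)\ll XB^2/H$ for $|t|\le1$. We make four changes, each with error $O(XB^2/H)$.

1. Replace $hD_t$ by the function $F$ of §6, using (9).
2. Expand $|j|/\varphi(|j|)=\sum_{r\mid j}\mu^2(r)/\varphi(r)$ and discard $r>P_1$. By (8), the error is $\ll XB^2\sum_{r>P_1}1/(r\varphi(r))\ll XB^2/P_1$.
3. For each remaining $r$, add the term $j=0$. By (8), the error is $\ll T^{-1}XB^{2.4}\log B=XB^{1.98}\log B$.
4. Discard the terms with $(n,N)>1$. The error is $o(X)$.

The function $F$ is supported on integers coprime to $r$, and $\Phi_t(x,x')=0$ when $|x-x'|>1$. So what remains is
$$\frac1T\sum_{r\le P_1}\frac{\mu^2(r)}{\varphi(r)}\sum_{\substack{n,n'\le2X,\ (n,rN)=1\\n\equiv n'\ (rN)}}F(n)\overline{F(n')}\,\Phi_t\Big(\frac nX,\frac{n'}X\Big). \tag{20}$$

For $|t|\le1$, the functions $\Phi_t$ are supported in $[1/2,2]^2$ and have uniformly bounded derivatives of each order. Mellin inversion gives
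$$\Phi_t(x,x')=\iint C_t(t_1,t_2)\,x^{it_1}x'^{-it_2}\,dt_1\,dt_2,\qquad C_t(t_1,t_2)\ll(1+|t_1|)^{-3}(1+|t_2|)^{-3}.$$
By orthogonality, Cauchy–Schwarz and Proposition 8, the inner sum in (20) has absolute value at most
$$\frac{X^2}{\varphi(rN)}\iint|C_t(t_1,t_2)|\sum_{\chi\bmod rN}|\widehat F(\chi,t_1)\widehat F(\chi,t_2)|\,dt_1\,dt_2\ll\frac{X^2B^2}{\varphi(r)NH}.$$
Since $X=TN$ and $\sum_r\varphi(r)^{-2}$ converges, (20) is $O(XB^2/H)$.

The major pairs therefore contribute $O(XBH^{-1/2})$. This proves Proposition 5, and with it Theorems 3, 2 and 1. ∎

## References

1. A. Balog, *On additive representation of integers*, Acta Math. Hungar. 54 (1989), 297–301.
2. A. A. Buchstab, *On those numbers in an arithmetic progression all prime factors of which are small in order of magnitude*, Dokl. Akad. Nauk SSSR 67 (1949), 5–8.
3. D. A. Burgess, *On character sums and L-series II*, Proc. London Math. Soc. 13 (1963), 524–536; *The character sum estimate with r = 3*, J. London Math. Soc. 33 (1986), 219–226.
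4. P. Erdős and R. L. Graham, *Old and New Problems and Results in Combinatorial Number Theory*, Geneva, 1980.
5. R. R. Hall and G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.
6. R. Holowinsky, *Sieving for mass equidistribution*, Ann. of Math. 172 (2010).
7. S. Jain, *Sums of integers with small prime factors*, arXiv:2611.21136.
8. O. Klurman, A. P. Mangerel and J. Teräväinen, *Multiplicative functions in short arithmetic progressions*, arXiv:1909.12280.
9. B. Liu, *Improved zero-free half-planes for the quasi-Riemann hypothesis*, arXiv:2610.12234.
10. K. Matomäki and M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).
11. K. Matomäki, M. Radziwiłł and T. Tao, *Correlations of the von Mangoldt and higher divisor functions II*, Math. Ann. 374 (2019).
12. H. L. Montgomery and R. C. Vaughan, *Multiplicative Number Theory I*, Cambridge University Press, 2007.
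13. OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, preprint, 30 September 2026.
14. A. Pascadi, *Smooth numbers in arithmetic progressions to large moduli*, arXiv:2304.11696.
15. A. Pascadi, *On the exponents of distribution of primes and smooth numbers*, arXiv:2505.00653.
16. T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).
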